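\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{property}{Property}
\renewcommand{\theproperty}{\Alph{property}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\MGL}{\mathit{MGL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\chara}{char}

\begin{document}

\title[The Hopf condition and the Hurwitz--Radon range]
{The Hopf condition and the Hurwitz--Radon range in every characteristic}
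\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hopf condition for compositions of nondegenerate
quadratic forms over every field, including fields of characteristic
$2$.  Outside a strip of logarithmic width we replace it by a condition
that is necessary and sufficient: if $n<r+s-6\log_2r-360$, then a
composition of type $[r,s,n]$ exists exactly when one can be obtained
by restricting a Hurwitz--Radon composition.  The coefficient $6$ cannot
be lowered below $2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field.  A \textbf{composition of type $[r,s,n]$} over $F$
consists of quadratic spaces $V$, $W$, $U$ of positive dimensions $r$,
$s$, $n$, with $V$ and $W$ nondegenerate, and a bilinear map
$f\colon V\times W\to U$ such that
\[ q_V(v)\cdot q_W(w)=q_U(f(v,w)). \]
Here a form $q$ is \emph{nondegenerate} if, over the algebraic closure,
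it vanishes on no nonzero vector in the radical of its polar form
$B(v,v')=q(v+v')-q(v)-q(v')$.  When $\chara(F)\neq2$ the basic examples
are the sum-of-squares formulas
\[ (x_1^2+\cdots+x_r^2)(y_1^2+\cdots+y_s^2)=z_1^2+\cdots+z_n^2, \]
in which each $z_i$ is bilinear.  Dugger and Isaksen \cite{DI1} proved
that such a formula forces the \emph{Hopf condition}: $\binom ni$ is
even for $n-r<i<s$.

This condition has content only when $n<r+s-1$, and one would like to
know exactly which types occur in that range.  The classical supply
comes from Hurwitz and Radon.  Set $\delta(r)=1,2,4,4,8,8,8,8$ for
$r=1,\dots,8$ and $\delta(r+8)=16\delta(r)$.  Their theorem says that,
away from characteristic $2$, a formula of type $[r,N,N]$ exists if and
only if $\delta(r)$ divides $N$.  To cover all fields, put
\[ \delta_F(r)=\begin{cases}
\delta(r)/2&\text{if $\chara(F)=2$, $r>8$, and $r\equiv3,4,5\pmod 8$,}\\
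\delta(r)&\text{otherwise.}\end{cases} \]
Our main result is the following.

\begin{thm}\label{th:main}
Let $F$ be any field, and suppose that a composition of type $[r,s,n]$
exists over $F$.
\begin{enumerate}[(a)]
\item $\binom ni$ is even for $n-r<i<s$.
\item If $n<r+s-6\log_2r-360$, then some multiple $N$ of $\delta_F(r)$
satisfies $s\leq N\leq n$.
\item If $n<r+s$ and $r\geq404$, then some multiple $N\geq 0$ of
$\delta_F(r)$ satisfies $|N-s|\leq2^{54}(n-s+1)$.
\end{enumerate}
\end{thm}

The conclusion of (b) is also sufficient for existence, so it settles
the problem in its range.

\begin{cor}\label{co:main}
Suppose that $n<r+s-6\log_2r-360$.  A composition of type $[r,s,n]$
exists over $F$ if and only if the interval $[s,n]$ contains a multiple
of $\delta_F(r)$.  If $\chara(F)\neq2$, the same holds for
sum-of-squares formulas; in particular their existence does not depend
on $F$.
\end{cor}

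The logarithm is necessary: over every field, (b) becomes false if $6$
is replaced by a number less than $2$, whatever the additive constant
(Proposition~\ref{pr:sharp}).  We have not found the best coefficient,
and we do not classify the types in the remaining strip.  Part (c) does
confine them to $O(r)$ of the exponentially many residue classes of $s$
modulo $\delta_F(r)$.  In all other classes it gives $n\geq r+s$.  No
obstruction to nonsingular real bilinear maps can give this bound, since
multiplication of polynomials is such a map with $n=r+s-1$.

\medskip

Here is some background; \cite{Sh} is the standard reference.  The Hopf
condition over $\R$ is due to Hopf, Stiefel and Behrend.  Shapiro and
Szyjewski \cite{SS} used Chow groups to prove a weaker statement in odd
characteristic, and \cite{DI1} obtained the full condition from motivic
cohomology.  Further topological conditions were then carried to odd
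characteristic: those from complex $K$-theory in \cite{DI2}, those from
real $K$-theory by Xie \cite{X}, and the cobordism conditions of Astey
\cite{As} and Davis \cite{Da} in \cite{DI3}.  Taken together these do not
imply (b); see Remark~\ref{re:compare}.  Exact answers near the
Hurwitz--Radon range were known in small codimension $n-s$.  For
$n-s\leq2$ see the work of Adem \cite{A} and Gauchman--Toth \cite{GT},
and the account in \cite[Ch.~14]{Sh}.  Lam and Yiu \cite{LY} treated a few
more codimensions over $\R$.  Zhang and Zhu \cite{ZZ} recently showed that
existence can depend on the field.  Their example $[12,12,18]$, which
occurs over $\C$ but not over $\R$, lies in the strip that
Corollary~\ref{co:main} leaves out.

\medskip

The proof of (b) combines two estimates.  The first is geometric.  As in
\cite{SS} and \cite{DI1}, a composition gives a relation on a product of
deleted quadrics.  Read in algebraic cobordism, the relation says that
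the interval $[s,n]$ nearly contains a multiple of a power of $2$ of
size about $2^{(r+s-n)/6}$.  This is the Astey--Davis obstruction.  The
difficulty is to establish it in characteristic $2$, where one can
neither use \'etale homotopy theory nor invert the characteristic.

The second estimate is part (c), and it is linear algebra.  We regard a
composition as three consecutive terms of a graded Clifford module.
A generic isotropic vector lets us lengthen this module by one term, at
the cost of two variables.  A long enough module must contain a true
Clifford module as a subquotient, and this places $s$ within $O(r)$ of a
multiple of $\delta_F(r)$.  Once $r+s-n$ passes $6\log_2r$ by a suitable
constant, the two multiples that we have found must coincide.

\subsection{Organization}
Section~\ref{se:basic} deduces (b) from (a), (c), and a divisibility
theorem.  Section~\ref{se:review} recalls what is needed about algebraic
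cobordism and constructs a version suited to positive characteristic.
Section~\ref{se:comp} proves (a) and the divisibility theorem, and
Section~\ref{se:chains} proves (c).  An appendix treats the
Hurwitz--Radon theorem in characteristic $2$.

\section{The basic argument}\label{se:basic}

Compositions survive field extension, so in proving necessary conditions
we always take $F$ algebraically closed.  With $g=\lfloor r/2\rfloor$,
there are then coordinates on $V$ in which
\begin{equation}\label{eq:normal}
q_V=\xi_1\eta_1+\cdots+\xi_g\eta_g\qquad\text{or}\qquad
q_V=\xi_1\eta_1+\cdots+\xi_g\eta_g+\zeta^2 .
\end{equation}
In particular $V$ has nondegenerate subspaces of every smaller
dimension, and so does $W$.  The form $q_U$ has the same shape in at most
$n$ coordinates.  Hence there are bilinear forms $\varphi_i,\psi_i$ on
$V\times W$ with
\begin{equation}\label{eq:split}
q_Vq_W=\varphi_0^2+\sum_{i=1}^{\lfloor n/2\rfloor}\varphi_i\psi_i,
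\qquad\text{where $\varphi_0=0$ if $n$ is even.}
\end{equation}
Also $f(v,-)$ is injective when $q_V(v)\neq0$, because $W$ is
nondegenerate.  Thus $n\geq s$, and likewise $n\geq r$.

The following theorem is proved in Section~\ref{se:comp}.

\begin{thm}\label{th:div}
Suppose that a composition of type $[r,s,n]$ exists over a field of any
characteristic.  Put $a=\lceil r/2\rceil-1$, $b=\lceil s/2\rceil-1$ and
$m=\lceil n/2\rceil$.  If $i,j,j'$ are nonnegative integers with
$j\leq a-i$, $j'\leq b-i$ and $j+j'=m+i$, then $2^{i+1}$ divides
$\binom{m+i}{j}$.
\end{thm}

We use it only through this consequence.

\begin{cor}\label{co:div}
If $i\geq0$ and $r+s-n\geq6i+5$, then some multiple of $2^{i+2}$ lies in
the interval $[s-2i,\,n+2i+1]$.
\end{cor}

\begin{proof}
We have $a+b-m\geq(r+s-n-5)/2\geq3i$.  Also $b\geq i$, since
$s\geq r+s-n$.  So the theorem applies with $j'=b-i$ and $j=m-b+2i$.
The $2$-adic valuation of $\binom{m+i}{j}$ is
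\[ \sum_{e\geq1}\Bigl(\Bigl\lfloor\frac{m+i}{2^e}\Bigr\rfloor
-\Bigl\lfloor\frac{j'}{2^e}\Bigr\rfloor
-\Bigl\lfloor\frac{j}{2^e}\Bigr\rfloor\Bigr). \]
Each term is $0$ or $1$, so some term with $e\geq i+1$ is nonzero.
Therefore a multiple $l$ of $2^{i+1}$ satisfies $b-i<l\leq m+i$, and $2l$
is the required number.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(b), assuming (a) and (c)]
Put $k=r+s-n$ and $i=\lfloor\log_2r\rfloor+54$.  The hypothesis gives
$k>6i+36$.  Since $r\geq k$, it also gives $r>360$, and then $r>408$.

By (c) there is a multiple $N$ of $\delta_F(r)$ with $|N-s|\leq2^{54}r$.
By Corollary~\ref{co:div} there is a multiple $N'$ of $2^{i+2}$ in
$[s-2i,n+2i+1]$; note that $|N'-s|\leq r$.  Now $\delta_F(r)$ is a power
of $2$, and
\[ \delta_F(r)\geq2^{(r-2)/2}\geq2^{i+2}>2^{55}r>|N-N'|. \]
It follows that $N=N'$.

It remains to move $N$ into $[s,n]$.  In $\mathbb F_2[[T]]$ we have
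$(1+T)^N\equiv1\pmod{T^r}$.  So (a), together with the symmetry of
binomial coefficients, says that the coefficient of $T^l$ in
$(1+T)^{n-N}$ vanishes for $n-s<l<r$.

If $N<s$, then $l=n-N$ lies in this range, because $s-N\leq2i<k$.  But
its coefficient is $1$.  If $N>n$, put $t=N-n$, so that
$1\leq t\leq2i+1\leq k-1$.  The series $(1+T)^{-t}$ then has $t$
consecutive zero coefficients.  Its coefficients satisfy a linear
recurrence of order $t$, so it is a polynomial, which is absurd.
Hence $s\leq N\leq n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:main}]
Only sufficiency is left.  If $[s,n]$ contains a multiple $N$ of
$\delta_F(r)$, then $r>360$, and Proposition~\ref{pr:exist} supplies a
composition of type $[r,N,N]$.  Restrict it to a nondegenerate
$s$-dimensional subspace and enlarge the target.
\end{proof}

\begin{prop}\label{pr:sharp}
Let $F$ be any field and $r=2^e$ with $e\geq4$.  There is a composition of
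type $[r,s,n]$ over $F$ with $s\geq r$ and $n=r+s-2\log_2r$ for which
$[s,n]$ contains no multiple of $\delta_F(r)$.
\end{prop}

\begin{proof}
Since $\delta_F(2e)$ divides $2^e$, Proposition~\ref{pr:exist} gives a
composition of type $[2e,r,r]$.  Interchange its two arguments.  Then take
the orthogonal sum with a composition of type $[r,N,N]$, where
$N=\delta_F(r)$.  The $r$-dimensional forms in the two are the same: a sum
of squares, or a hyperbolic form if $\chara(F)=2$.  The result has type
$[r,N+2e,N+r]$, and $r<N$.
\end{proof}

\begin{remark}\label{re:compare}
For large $c$, Theorem~\ref{th:main}(b) excludes the type
$[4c,\,2^c-3c,\,2^c]$.  This type satisfies the Hopf condition, and the
conditions of \cite{DI2} and \cite{X} are vacuous for it.  It also passes
the test of \cite{DI3}.  The group occurring there has exponent at most
$2^{c/6+O(1)}$, while the relevant binomial coefficients are divisible by
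$2^{c-O(\log c)}$.
\end{remark}

\begin{remark}
In characteristic $2$ there is a composition of type $[12,32,32]$, by
Proposition~\ref{pr:exist}.  By Adams's theorem \cite{Ad} there is no
nonsingular real bilinear map of this type.  So some topological
obstructions fail in characteristic $2$, although those of
Theorem~\ref{th:main}(a) and Theorem~\ref{th:div} survive.
\end{remark}

\section{Review of algebraic cobordism}\label{se:review}

\subsection{Basic properties}
Let $\MGL$ be the algebraic cobordism spectrum.  It is defined over any
base and is compatible with pullback.  Its formal group law gives a map
from the Lazard ring $L=\Z[\lambda_1,\lambda_2,\dots]$ to its
coefficients, with $\lambda_j$ in degree $(-2j,-j)$.  We write $x+_Ly$ for
the universal formal group law and $[2](x)$ for $x+_Lx$.

For an $\MGL$-module $E$ over a field and a smooth scheme $X$, put
$E(X)=\bigoplus_qE^{2q,q}(X)$.  This is a graded $L$-module.  First Chern
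classes of line bundles act on it, and tensor product of line bundles
corresponds to $+_L$.  The first two properties below are standard; see
\cite{De}.

\begin{property}
$E(\P^k\times X)=E(X)[x]/(x^{k+1})$, where $x=c_1(\cO(1))$.  A
Zariski-locally trivial bundle of affine spaces induces an isomorphism
on $E$.
\end{property}

\begin{property}
For a smooth divisor $\iota\colon D\to X$ there is an exact sequence
\[ E^{p-2,q-1}(D)\xrightarrow{\ \iota_!\ }E^{p,q}(X)\to E^{p,q}(X-D)\to
E^{p-1,q-1}(D), \]
and $\iota_!\iota^*$ is multiplication by $c_1(\cO(D))$.
\end{property}

Let $H\Z$ be the motivic cohomology spectrum.  Recall that
$H^{p,q}(X)=0$ for $p>2q$ when $X$ is smooth over a field.

\begin{property}
Over a field $K$ of characteristic $0$ we have
$\MGL/(\lambda_1,\lambda_2,\dots)\simeq H\Z$.  Moreover
$\MGL(\Spec K)=L$, and $\MGL^{p,q}(\Spec K)=0$ for $p>2q$.  This is the
theorem of Hopkins, Morel and Hoyois \cite{Hy}.
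\end{property}

\begin{property}
Let $R$ be a discrete valuation ring of mixed characteristic, and let $i$
and $j$ be the inclusions of its closed and generic points.  There is a
ring spectrum $H\Z$ over $R$ which represents Bloch's higher Chow groups,
pulls back to the usual $H\Z$ along $i$ and $j$, and satisfies
$i^!H\Z\simeq\Sigma^{-2,-1}H\Z$.  This is due to Spitzweck \cite{Sp}.
\end{property}

\subsection{Specialization}
The version of Property (C) proved in \cite{Hy} for positive
characteristic requires inverting the characteristic.  In characteristic
$2$ this would destroy the information we want.  Instead we specialize a
module from characteristic $0$.  Frankland and Spitzweck \cite{FS} and
Primozic \cite{Pr} used the same device to study Steenrod operations.

\begin{prop}\label{pr:theory}
Let $F$ be algebraically closed, let $d\geq1$, and let
$I=(\lambda_1^d,\dots,\lambda_d^d,\lambda_{d+1},\lambda_{d+2},\dots)
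\subset L$.  There is an $\MGL$-module $E$ over $F$ such that
\begin{enumerate}[(i)]
\item $E^{p,q}(X)=0$ for $p>2q$ and all smooth $X$;
\item $E(\Spec F)\cong L/I$ as graded $L$-modules.
\end{enumerate}
\end{prop}

\begin{proof}
Over a field $K$ of characteristic $0$, let $M$ be the quotient of $\MGL$
by the listed generators of $I$.  Each $\MGL/\lambda_j^d$ is a finite
iterated extension of shifts $\Sigma^{2k,k}\MGL/\lambda_j$.  By Property
(C), $M$ is therefore a finite iterated extension of spectra
$\Sigma^{2k,k}H\Z$, and so it satisfies (i).  For (ii), kill the generators
one at a time.  The long exact sequences show that the coefficients keep
vanishing for $p>2q$, and that for $p=2q$ each step just forms the
quotient $L$-module.  This settles characteristic $0$.

If $\chara(F)>0$, let $R$ be the ring of Witt vectors of $F$, let $K$ be
its fraction field, and put $E=i^*j_*M$.  This is an $\MGL$-module.
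Applying $i^*$ to the localization triangle
$i_*i^!H\Z\to H\Z\to j_*j^*H\Z$ and using Property (D), we get a triangle
\[ H\Z\to i^*j_*H\Z\to\Sigma^{-1,-1}H\Z \]
over $F$.  The outer terms satisfy (i).  Hence so does the middle term,
and so does $E$.

Call a spectrum $G$ over $R$ \emph{good} if
$(j_!j^*G)^{p,q}(\Spec R)=0$ for $p\geq2q$.  By the triangle
$j_!j^*G\to G\to i_*i^*G$, this means that
\[ G^{p,q}(\Spec R)\to(i^*G)^{p,q}(\Spec F) \]
is bijective for $p\geq2q$ and surjective for $p=2q-1$.  The spectrum
$H\Z$ is good.  Indeed, for $p\geq2q$ both groups vanish, except for $\Z$
in degree $(0,0)$.  For $p=2q-1$ the target vanishes, except for $F^*$ in
degree $(1,1)$, and units lift to $R$.

Goodness depends only on $j^*G$, so $j_*H\Z$ is good.  It is preserved by
extensions and by $\Sigma^{2k,k}$, so $j_*M$ is good.  Thus the $L$-linear
map $M(\Spec K)=(j_*M)(\Spec R)\to E(\Spec F)$ is bijective, which proves
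(ii).
\end{proof}

\section{Computations}\label{se:comp}

Let $Q_V\subset\P(V)$ be the smooth quadric $q_V=0$ and let
$DQ_V=\P(V)-Q_V$; similarly for $W$.  We write $x$ and $y$ for the
hyperplane classes of $\P(V)$ and $\P(W)$.

The Hopf condition needs only Chow groups.  For $n$ even the argument
below is essentially that of \cite{SS}.  For $n$ odd we make use of the
square in \eqref{eq:split}.

\begin{proof}[Proof of Theorem~\ref{th:main}(a)]
First, $x^g$ is divisible by $2$ in $\CH^*(Q_V)$, where
$g=\lfloor r/2\rfloor$.  To see this, use the coordinates
\eqref{eq:normal}.  Cut by $\eta_1=\cdots=\eta_g=0$ if $r$ is odd, and by
$\eta_1=\cdots=\eta_{g-1}=\xi_g-\eta_g=0$ if $r$ is even.  Either section
is a double linear space, possibly empty.  The same applies to $W$.

Suppose that $\binom ni$ is odd for some $n-r<i<s$.  Passing to
nondegenerate subspaces, we may assume that $s=i+1$ and $r=n-i+1$.  By
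Lucas's theorem $r-1$ and $s-1$ are not both odd.  After interchanging $V$
and $W$ if necessary, we have $s=2b+1$ and $r\in\{2a+1,2a+2\}$.  Then
$\lfloor n/2\rfloor=a+b$, and $\binom{a+b}{a}$ is odd.

In $X=\P(V)\times\P(W)$ consider the divisors $D_1=Q_V\times\P(W)$ and
$D_2=\P(V)\times Q_W$.  The forms $\varphi_1,\dots,\varphi_{a+b}$ are
sections of $\cO(1,1)$.  So $(x+y)^{a+b}$ is represented by a cycle
$\Gamma$ supported on their common zero locus \cite[Ch.~2]{Fu}.  We have
\[ \deg(\Gamma\cdot x^gy^b)=\binom{a+b}{a}. \]
For a contradiction, we show that $\deg(C\cdot x^gy^b)$ is even for every
component $C$ of $\Gamma$.

If $C$ lies in $D_1$ or $D_2$, this follows from the first paragraph.
Otherwise $q_Vq_W=\varphi_0^2$ is not identically zero on $C$.  So $n$ is
odd, $r=2a+2$, and
\[ D_1\cdot C+D_2\cdot C=2\operatorname{div}(\varphi_0|_C) \]
as cycles.  Thus each component of $D_1\cdot C$ either has even
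multiplicity or lies in $Q_V\times Q_W$.  The quadric $Q_V$ contains a
linear space $\Lambda$ of codimension $g$ in $\P(V)$.  By the projection
formula, $\deg(C\cdot x^gy^b)$ is the intersection number
\[ (D_1\cdot C)\cdot[\Lambda\times\P(W)]\cdot y^b \]
on the smooth scheme $D_1$.  This is even, because $y^b$ is divisible by
$2$ on $Q_V\times Q_W$.
\end{proof}

We turn to Theorem~\ref{th:div}, and let $a$, $b$, $m$ be as in its
statement.

\begin{prop}\label{pr:relation}
If a composition of type $[r,s,n]$ exists, then $(x+_Ly)^m=0$ in
\[ L[x,y]/\bigl(x^{a+1},\,y^{b+1},\,[2](x),\,[2](y)\bigr). \]
\end{prop}

\begin{proof}
Take $E$ from Proposition~\ref{pr:theory} with $d>a+b$.  We claim that
\begin{equation}\label{eq:DQ}
E(DQ_V\times T)=E(T)[x]/(x^{a+1},[2](x))
\end{equation}
for every smooth $T$.  This is clear for $r=1$.  For $r\geq2$, let
$\Lambda\subset Q_V$ be the linear space on which all coordinates other
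than the $\xi$'s vanish.  Then $\P(V)-\Lambda$ is a vector bundle over
$\P^a$, so
\[ E((\P(V)-\Lambda)\times T)=E(T)[x]/(x^{a+1}). \]
The map $[\eta]\colon Q_V-\Lambda\to\P^{g-1}$ is a bundle of affine
spaces: over the chart $\eta_k=1$ one solves for $\xi_k$.  By Property
(A), every class on the divisor $(Q_V-\Lambda)\times T$ is therefore
restricted from $(\P(V)-\Lambda)\times T$.  So the image of $\iota_!$ in
Property (B) consists of the multiples of $c_1(\cO(2))=[2](x)$.  When
$p=2q$ the last term of that sequence vanishes, by
Proposition~\ref{pr:theory}(i).  This proves \eqref{eq:DQ}.

Applying \eqref{eq:DQ} twice identifies $E(DQ_V\times DQ_W)$ with the
ring in the statement, taken modulo $I$.  In \eqref{eq:split} there are
$m$ forms $\varphi_k$, if we omit $\varphi_0$ for even $n$, and they have
no common zero on $DQ_V\times DQ_W$.  They define a map to $\P^{m-1}$
which pulls $\cO(1)$ back to $\cO(1,1)$.  Hence $(x+_Ly)^m=0$ modulo $I$.

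Finally, give $x$ and $y$ degree $1$ and $\lambda_j$ degree $-j$.  The
ideal generated by $I$ in $L[x,y]/(x^{a+1},y^{b+1})$ lies in degrees at
most $a+b-d<0$.  So it has no effect in degree $m$.
\end{proof}

To extract numbers from this relation we evaluate it on the points of
order $2$ of an elliptic curve.  The curve and the cubic below are those
used by Rezk \cite{Re}.

\begin{proof}[Proof of Theorem~\ref{th:div}]
Let $\Z_2$ denote the $2$-adic integers.  Put $t=-x-y$ and
\[ A=\Z_2[[x,y]]/(2-xyt). \]
This is a complete regular local ring with parameters $x,y$.  In
particular it is a domain, in which $x$, $y$, $t$ are distinct and nonzero.
They are the roots of $T^3-\alpha T-2$, where $\alpha=x^2+xy+y^2$.

The curve $Y^2+\alpha XY+Y=X^3$ has unit discriminant $\alpha^3-27$.  In
the coordinates $u=X/Y$ and $v=1/Y$ its equation is
$v+\alpha uv+v^2=u^3$.  The condition $2Y+\alpha X+1=0$ for a point of
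order $2$ becomes $2+\alpha u+v=0$.  Hence the three points of order $2$
are $(u,v)=(u,-u^3)$ for $u=x,y,t$.  Their coordinates lie in the maximal
ideal, so they are added by the formal group law of the curve in the
parameter $u$ \cite[Ch.~IV]{Si}.  Under the map $L\to A$ classifying this
law we therefore have $[2](x)=[2](y)=0$ and $x+_Ly=t$.
Proposition~\ref{pr:relation} now gives
\[ t^m\in J:=(x^{a+1},\,y^{b+1},\,2-xyt)\subset\Z_2[[x,y]]. \]

For $G\in\Z_2[[x,y]]$, let $\Phi(G)\in\Q_2$ be the coefficient of
$x^ay^b$ in
\[ \frac{G}{2-xyt}=G\sum_{e\geq0}\frac{(xyt)^e}{2^{e+1}}. \]
Clearly $\Phi(J)\subseteq\Z_2$.  Take $G=x^{a-i-j}y^{b-i-j'}t^m\in J$.
It is homogeneous of degree $a+b-3i$, so only the term $e=i$
contributes.  Thus $\Phi(G)=\pm\binom{m+i}{j}/2^{i+1}$ lies in $\Z_2$.
\end{proof}

\section{Clifford chains}\label{se:chains}

This section proves Theorem~\ref{th:main}(c) and does not depend on the
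previous two.  The field $F$ is algebraically closed, and $(V,q)$ is a
nonzero nondegenerate quadratic space with polar form $B$.

\begin{defn}
A \textbf{chain} of length $\ell$ over $V$ is a finite-dimensional graded
vector space $M=M_0\oplus\cdots\oplus M_\ell$ with an operator $z$ of
degree $2$ and operators $v$ of degree $1$, depending linearly on
$v\in V$, such that $v^2=q(v)z$.

The chain is \textbf{self-dual of sign $(\sigma,\theta)$}, where
$\sigma,\theta=\pm1$, if it has perfect pairings
$M_i\times M_{\ell-i}\to F$ satisfying
\[ \ip{m}{m'}=\sigma\ip{m'}{m}\qquad\text{and}\qquad
\ip{vm}{m'}=\theta\ip{m}{vm'}. \]
\end{defn}

In any chain $vv'+v'v=B(v,v')z$.  The vectors with $q(v)=1$ span $V$ and
satisfy $v^2=z$.  So $z$ commutes with $V$, and in a self-dual chain it is
self-adjoint.

We measure how far $M$ is from being periodic by the numbers
\[ \kappa_i(M)=\dim\ker(z\colon M_i\to M_{i+2})\quad(0\leq i\leq\ell-2),
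\qquad e(M)=\dim M_1-\dim zM_0 . \]
If $M$ is self-dual, then
\begin{equation}\label{eq:coker}
\dim M_{i+2}/zM_i=\kappa_{\ell-2-i}(M).
\end{equation}
If moreover $\ell\geq3$, then
\begin{equation}\label{eq:e}
e(M)\leq\kappa_1(M)+\kappa_{\ell-2}(M).
\end{equation}
Indeed, when $q(v)\neq0$ the kernel of $v\colon M_1\to M_2$ lies in that
of $z$.  So $\dim M_1\leq\kappa_1(M)+\dim M_2$, and we apply
\eqref{eq:coker} with $i=0$.

The main construction lengthens a chain.  It rests on the familiar fact
that, at a point of maximal rank in a family of matrices, every tangent
vector maps the kernel into the image (compare \cite{Fl}).

\begin{prop}\label{pr:reduce}
Let $M$ be a self-dual chain over $V$ of length $\ell\geq2$ and sign
$(\sigma,\theta)$, where $\dim V\geq3$.  Then there is a self-dual chain
$M'$ of length $\ell+1$ and sign $(\sigma\theta,-\theta)$, over a
nondegenerate subspace $V'\subset V$ of codimension $2$, such that
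\begin{enumerate}[(a)]
\item $\kappa_i(M')\leq\kappa_i(M)$ for $0\leq i\leq\ell-2$;
\item $\kappa_{\ell-1}(M')\leq e(M)$;
\item $-\kappa_0(M)\leq\dim M_0-2\dim M'_0\leq2e(M)$.
\end{enumerate}
\end{prop}

\begin{proof}
The nonzero isotropic vectors of $V$ form a smooth irreducible variety.
Choose a point $p$ on it at which each map $p\colon M_i\to M_{i+1}$ has
its largest rank, say $\rho_i$.  Choose an isotropic $p^*$ with
$B(p,p^*)=1$, and let $V'=\{p,p^*\}^\perp$.  Then $p^2=0$,
$z=pp^*+p^*p$, and each $v\in V'$ anticommutes with $p$.  We have
\begin{equation}\label{eq:tangent}
z(\ker p)\subseteq\im p\qquad\text{and}\qquad
v(\ker p)\subseteq\im p\quad\text{for }v\in V'.
\end{equation}
The first inclusion is clear.  For the second, the minors of size
$\rho_i+1$ vanish on our variety, and $v$ is tangent to it at $p$.  So they
vanish at $p+tv$ modulo $t^2$.  Choose bases in which
$p=\left(\begin{smallmatrix}I&0\\0&0\end{smallmatrix}\right)$.  The minors
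containing the block $I$ show that the lower right block of $v$ is zero,
as required.

Now define
\[ M'_0=\ker(p|_{M_0}),\qquad M'_i=pM_{i-1}\quad(1\leq i\leq\ell),\qquad
M'_{\ell+1}=M_\ell/pM_{\ell-1}. \]
For $m\in M_i$ write $p*m$ for $pm$ if $i<\ell$, and for the class of $m$
in $M'_{\ell+1}$ if $i=\ell$.  Thus $M'_{i+1}=p*M_i$.  On $M'_0$ let
$v\in V'$ and $z$ act as they do in $M$, and in positive degrees put
\[ v(p*m)=-p*(vm),\qquad z(p*m)=p*(zm). \]
These operators are well defined by \eqref{eq:tangent}.  Whenever the
target has degree at most $\ell$ they are the restrictions of the
operators of $M$.  This proves (a), and also the relation $v^2=q(v)z$ on
$M'_0$.  In positive degrees the relation follows from the displayed
formulas.

For $0\leq i\leq\ell$, $m'\in M'_i$ and $m\in M_{\ell-i}$, set
\[ \ip{m'}{p*m}'=\ip{m'}{m}. \]
The kernel and image of $p$ are each other's annihilators, so this is a
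well-defined perfect pairing $M'_i\times M'_{\ell+1-i}\to F$.  For
$1\leq i\leq\ell$ we have
\[ \ip{pm_1}{pm_2}'=\ip{pm_1}{m_2}=\sigma\theta\ip{pm_2}{m_1}
=\sigma\theta\ip{pm_2}{pm_1}', \]
and we define the pairing on $M'_{\ell+1}\times M'_0$ by the same
symmetry.  If $i<\ell$, $m'\in M'_i$ and $m\in M_{\ell-i-1}$, then
\[ \ip{vm'}{p*m}'=\ip{vm'}{m}=\theta\ip{m'}{vm}
=-\theta\ip{m'}{v(p*m)}'. \]
The corresponding identity for $i=\ell$ follows from the case $i=0$ by
symmetry.  So $M'$ is self-dual of the stated sign.

Put $d=\dim M_0$ and $\tau=\dim zM_0=d-\kappa_0(M)$.  Since $p^2=0$,
\[ \rho_0+\rho_1\leq\dim M_1=\tau+e(M). \]
By \eqref{eq:coker} and (a),
\[ \kappa_{\ell-1}(M')=\dim M'_2/zM'_0
=\rho_1-(d-\rho_0-\kappa_0(M'))\leq\rho_0+\rho_1-\tau\leq e(M). \]
This is (b).  On $M_0$ both $pp^*$ and $p^*p$ have rank at most
$\min(\rho_0,\rho_1)$, by the choice of $p$.  Hence $\tau\leq2\rho_0$ and
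$\tau\leq2\rho_1$, and so $\tau\leq2\rho_0\leq\tau+2e(M)$.  As
$d-2\dim M'_0=2\rho_0-d$, this gives (c).
\end{proof}

The next lemma says that a bounded power of $z$ kills any small chain.
Its proof is modeled on Joseph's proof of Bernstein's inequality for the
Weyl algebra \cite[Ch.~9]{Co}.

\begin{lemma}\label{le:small}
Let $S$ be a chain over $V$ with $\dim S_j\leq D$ for $i\leq j\leq i+2k$,
and let $g=\lfloor\dim V/2\rfloor$.  If $\binom gk>(k+1)D^2$, then
$z^kS_i=0$.
\end{lemma}

\begin{proof}
Choose $p_1,\dots,p_g,p_1^*,\dots,p_g^*\in V$ with $B(p_a^*,p_b)$ equal to
$1$ for $a=b$ and $0$ otherwise.  For $I=\{a_1<\cdots<a_k\}$ put
$p_I=p_{a_1}\cdots p_{a_k}$.  By counting dimensions, there are scalars
$c_I$, not all zero, such that $\omega=\sum c_Ip_I$ vanishes on each of
$S_i,\dots,S_{i+k}$.

Let $\partial_a$ be the graded commutator with $p_a^*$.  It is a graded
derivation which sends $p_a$ to $z$ and kills $z$ and the other $p_b$.
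Choosing $I$ with $c_I\neq0$, we get
\[ \partial_{a_k}\cdots\partial_{a_1}\omega=\pm c_Iz^k. \]
The left side is a sum of terms $\pm P\omega P'$ in which $P'$ is a
product of at most $k$ vectors.  Each such term vanishes on $S_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(c)]
Put $\epsilon=n-s+1$, so that $1\leq\epsilon\leq r$.  Let $B_U$ and $B_W$
be the polar forms on $U$ and $W$.  Define a chain $M^{(0)}$ over $V$ with
terms $W$, $U/\operatorname{rad}B_U$ and $W^*$ by
\[ vw=f(v,w),\qquad vu=B_U(u,f(v,-)),\qquad zw=B_W(w,-). \]
Polarizing the composition identity in $w$ gives $v^2=q_V(v)z$.  The form
$B_U$ and the evaluation pairing make $M^{(0)}$ self-dual of sign $(1,1)$.
The radical of $B_W$ has dimension at most $1$, so
$\kappa_0(M^{(0)})\leq1$ and $e(M^{(0)})\leq\epsilon$.

Apply Proposition~\ref{pr:reduce} repeatedly to obtain chains $M^{(t)}$
of length $t+2$, for $t\leq44$.  Write $e_t=e(M^{(t)})$ and
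$d_t=\dim M^{(t)}_0$.  Parts (a) and (b) of that proposition give
$\kappa_0(M^{(t)})\leq1$ and $\kappa_i(M^{(t)})\leq e_{i-1}$ for
$1\leq i\leq t$.  Then \eqref{eq:e} gives $e_t\leq e_0+e_{t-1}$, so
$e_t\leq(t+1)\epsilon$.  By part (c), $|d_t-2d_{t+1}|\leq88\epsilon$ for
$t\leq43$, and therefore
\begin{equation}\label{eq:size}
|s-2^{44}d_{44}|\leq88\cdot2^{44}\epsilon .
\end{equation}

Let $M=M^{(44)}$.  It is a chain of length $46$ over a space $V'$ of
dimension $r-88$, and $\kappa_i(M)\leq44\epsilon$ for all $i$.  The
operation $(\sigma,\theta)\mapsto(\sigma\theta,-\theta)$ has period $4$,
so $M$ has sign $(1,1)$.

We apply Lemma~\ref{le:small} with $k=7$ to the subchain $S=\ker z^8$.  For
$j\leq30$ we have $\dim S_j\leq D:=352\epsilon$.  Since $r\geq404$, the
number $g=\lfloor(r-88)/2\rfloor$ satisfies $g-6\geq3r/8$, and
$r^5>10^{13}$.  Hence
\[ \binom g7\geq\frac{(3r/8)^7}{5040}>2\cdot10^{-7}r^7>10^6r^2>8D^2. \]
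The lemma shows that $\ker z^8=\ker z^7$ on $M_i$ for $i\leq16$.  On
$M_{14}$ we also have $\ker z^9=\ker z^7$: if $z^9m=0$, then the case
$i=16$ applied to $zm$ gives $z^8m=0$.

For $j=14,15,16$ let $P_j=M_j/\ker z^7$.  By what we have just shown,
\[ (m,m')_j=\ip{m}{z^{23-j}m'} \]
is a nondegenerate symmetric bilinear form on $P_j$.  Each $v\in V'$
induces maps $P_{14}\to P_{15}\to P_{16}$, and
$(vm,vm')_{j+1}=q(v)(m,m')_j$.  Taking $q(v)\neq0$ shows that
$\dim P_{14}\leq\dim P_{15}\leq\dim P_{16}$.  The outer two dimensions are
the ranks of $z^8\colon M_{14}\to M_{30}$ and
$z^8\colon M_{16}\to M_{32}$.  These maps are transposes of each other.  So
all three spaces have the same dimension $\mu$, and by
Proposition~\ref{pr:HR} it is a multiple of $\delta_F(r-88)$.  Therefore
$N=2^{44}\mu$ is a multiple of $\delta_F(r)$.

Finally, $\mu$ is the rank of $z^7\colon M_{16}\to M_{30}$.  It is at least
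the rank of $z^{15}$ on $M_0$, so $\mu\geq d_{44}-15\cdot44\epsilon$.  It is
at most $\dim M_{16}$, so $\mu\leq d_{44}+8\cdot44\epsilon$ by
\eqref{eq:coker}.  Together with \eqref{eq:size} this gives
\[ |N-s|\leq(660+88)\,2^{44}\epsilon<2^{54}\epsilon. \qedhere \]
\end{proof}

\appendix

\section{Hurwitz--Radon compositions}

Away from characteristic $2$, both statements below are the theorem of
Hurwitz and Radon \cite[Ch.~1]{Sh}, so we give proofs only in
characteristic $2$.  The ingredients are classical: compositions in
characteristic $2$ go back to Albert \cite{Al}, and the quadratic form on
spinors to Chevalley \cite{Ch}.  When $\chara(F)=2$ and $r\geq7$, our
definition amounts to
\[ \delta_F(r)=\begin{cases}2^{r/2}&\text{if }r\equiv2\pmod4,\\
2^{\lfloor(r-1)/2\rfloor}&\text{otherwise.}\end{cases} \]

\begin{prop}\label{pr:HR}
Let $F$ be algebraically closed and let $(V,q)$ be nondegenerate of
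dimension $r\geq7$.  Let $P$ and $P'$ be spaces of the same dimension $\mu$
with nondegenerate symmetric bilinear forms.  If there is a bilinear map
$V\times P\to P'$ with $(vm,vm')=q(v)(m,m')$, then $\delta_F(r)$ divides
$\mu$.
\end{prop}

\begin{proof}
Let $v^*\colon P'\to P$ be the adjoint of $v$, so that $v^*v=q(v)$.  Since
the dimensions agree, $vv^*=q(v)$ when $q(v)\neq0$, and hence for all $v$.
Thus $P\oplus P'$ is a graded module over the Clifford algebra, and $P$ is
a module over its even part $C_0$.  The algebra $C_0$ is a matrix algebra
of degree $2^{\lfloor(r-1)/2\rfloor}$ if $r$ is odd, and a product of two
such algebras if $r$ is even \cite[\S11]{EKM}.  This proves the claim
unless $r=2g$ with $g$ odd.

In that case take a hyperbolic basis $p_i,p_i^*$.  In characteristic $2$
the two primitive central idempotents of $C_0$ are $\pi=\sum p_ip_i^*$ and
$1-\pi$.  The adjoint of $\pi$ on $P$ is $\sum p_i^*p_i=g-\pi=1-\pi$.  So
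the two idempotents have the same rank, and $2^g$ divides $\mu$.
\end{proof}

\begin{prop}\label{pr:exist}
Let $F$ be any field, let $r\geq7$, and let $N$ be a positive multiple of
$\delta_F(r)$.  There is a composition of type $[r,N,N]$ over $F$.  Its
forms can be taken to be sums of squares if $\chara(F)\neq2$, and of the
shape \eqref{eq:normal} if $\chara(F)=2$.
\end{prop}

\begin{proof}
By taking orthogonal sums we may assume $N=\delta_F(r)$.  Put
$g=\lfloor r/2\rfloor\geq3$.  Let $S$ be the exterior algebra on $F^g$, with
its basis $e_I$ indexed by the subsets of $\{1,\dots,g\}$.  Give it the
hyperbolic form
\[ q_S\Bigl(\sum c_Ie_I\Bigr)=\sum_{\{I,I^c\}}c_Ic_{I^c}, \]
where the sum is over unordered pairs of complementary sets.  Let $p_i$ and
$p_i^*$ be exterior multiplication and contraction in the $i$th
coordinate.  In characteristic $2$ the operator
\[ v=\zeta+\sum_i(\xi_ip_i+\eta_ip_i^*) \]
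is self-adjoint for the polar form of $q_S$, and its square is
$q(v)=\zeta^2+\sum\xi_i\eta_i$.  So the quadratic form
$w\mapsto q_S(vw)-q(v)q_S(w)$ has zero polar form.  It also vanishes on
each $e_I$.  Indeed, two sets occurring in $ve_I$ differ in at most two
elements, and so they are not complementary.  Hence this form is zero, and
we have a composition of type $[2g+1,2^g,2^g]$.

Setting $\zeta=0$ gives type $[2g,2^g,2^g]$.  If $g$ is even, then $q_S$ is
hyperbolic on each of the even and odd parts of $S$.  Restricting to the
even part then gives type $[2g,2^{g-1},2^{g-1}]$.
\end{proof}

\end{document}
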